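\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CT}{\operatorname{CT}_\zeta}
\newcommand{\MV}{\operatorname{MV}}
\newcommand{\coef}[2][i]{\left\langle #2\right\rangle_{#1}}

\begin{document}

\title{Universality of tropical refined invariants in small codegree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the coefficients of small codegree of the Block--Göttsche invariants of arbitrary toric surfaces, in every genus. For a smooth polygon, the coefficient of codegree $i$ is given by a universal polynomial as soon as all edges have length greater than $i$ (greater than $i+1$ for the projective plane). This bound does not depend on the genus, and it is sharp. The generating series of these polynomials is a product of powers of four explicit series, and a singular corner modifies it by a local factor.

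As a consequence, the refined Severi degrees of any smooth toric surface satisfy the product formula predicted by Göttsche and Shende, and we obtain a closed formula for Göttsche's series $B_2$. We also show that the quasi-modularity conjecture of Blomme and Mével fails from genus $2$ on.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}
Let $\Delta\subset\R^2$ be a convex integer polygon, with $\iota_\Delta$ integer points in its interior, $\ell_\Delta$ integer points on its boundary, and $\chi_\Delta$ vertices. We drop the index $\Delta$ when it is clear. For $0\le g\le\iota$, the tropical refined invariant $G_\Delta(g)$ of Block and Göttsche is a symmetric Laurent polynomial of degree $\iota-g$, see \cite{BG,IM}. We call its variable $x$. Its coefficient of codegree $i$, that is of degree $\iota-g-i$, is denoted by $\coef{G_\Delta(g)}$.

Let $\Delta_{a,b,n}$ be the convex hull of $(0,0)$, $(0,a)$, $(b,a)$ and $(an+b,0)$, and let $\Delta_d=\Delta_{d,0,1}$. Brugallé and Jaramillo Puentes \cite[Theorems 1.1--1.3]{BJP} proved that $\coef{G_{\Delta_{a,b,n}}(g)}$ is polynomial in $(a,b,n)$ when
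\[
b>i,\qquad b+n>(g+2)i+g,\qquad a\ge i+2g+2,
\]
with a variant for $b=0$. They asked whether these polynomials come from universal ones, and what happens when the genus and the number of nodes both vary. Universality has since been proved for $h$-transverse polygons in genus $0$ by Mével \cite{Mev}. For smooth $h$-transverse polygons with two horizontal edges, it was proved for $g=1$ and for $i=1$ by Blomme and Mével \cite{BlM}.

Here we treat all $g$, all $i$ and all polygons. We gather the invariants of $\Delta$, normalized as in \cite{BlM}, into the polynomial
\[
Z_\Delta(u,x)=\sum_{g,i}\coef{G_\Delta(g)}\,u^g\,x^i\,(1-x)^{\ell+2g-2}.
\]

The answer involves four series $A,B,C,E\in\Q(u)[[x]]$. Write $[n]_\zeta=\frac{\zeta^{n/2}-\zeta^{-n/2}}{\zeta^{1/2}-\zeta^{-1/2}}$ and $p(x)=\prod_{n\ge1}(1-x^n)^{-1}$. Consider
\[
\tau=\sum_{w,n\ge1}n\,x^{w(n-1)}(1-x^w)^2Q^{wn},\qquad
\sigma(\zeta)=\sum_{w,n\ge1}w\,x^{w(n-1)}(1-x^w)^2Q^{wn}\,[n]_\zeta^2,
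\]
which are power series in $x$ with coefficients rational in $Q$. Since $\tau\equiv Q/(1-Q)$ modulo $x$, the equation $\tau=1/u$ has a unique solution $Q\in\Q(u)[[x]]$ with $Q\equiv 1/(1+u)$. We put
\[
q=xQ,\qquad \nabla=\prod_{n\ge1}(1-q^n)^{20}(1-q^{n-1}Q)^2(1-q^n/Q)^2 .
\]
Next, consider the equations, one for each $j\ge0$,
\begin{equation}\label{eq:half}
(1-x)\sum_{t\ge j}x^tz_0\cdots z_t+\sum_{1\le s\le j\le t}\ \sum_{w\ge1}(1-x^w)^2x^{w(t-s)}(z_s\cdots z_t)^w=\frac1u .
\end{equation}
Modulo $x$ they read $z_0=1/u$ and $z_j/(1-z_j)=1/u$. Hence they have a unique solution, which is computed order by order in $x$. We will see that $z_j\equiv Q$ modulo $x^j$. Denoting by $\CT$ the constant term in $\zeta$, we define
\begin{align*}
A&=\frac1Q, & B&=\exp\Big(-\tfrac12\CT\log\big(u^2Q\,\sigma(\zeta)\big)\Big),\\
C&=p(q)\prod_{j\ge1}\Big(\frac Q{z_j}\Big)^j, & E&=\Big(\frac{Q}{\nabla\,\sigma(1)}\Big)^{1/2}.
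\end{align*}
Modulo $x$, one has $A\equiv1+u$ and $B\equiv C\equiv E\equiv1$.

A polygon is \emph{smooth} if its toric surface is. For such a polygon, let $\nu_\Delta$ be the smallest integer length of an edge, except that $\nu_\Delta=d-1$ if $\Delta$ is equivalent to $\Delta_d$.

\begin{thm}\label{thm:main}
For any smooth polygon $\Delta$, one has
\[
Z_\Delta\equiv A^{\iota}\,B^{\ell}\,C^{\chi-12}\,E \mod x^{\nu_\Delta}.
\]
\end{thm}

\begin{cor}\label{cor:poly}
For any $g,i\ge0$, the polynomial
\[
P_{g,i}(\iota,\ell,\chi)=[u^gx^i]\ (1-x)^{2-2g-\ell}A^{\iota}B^{\ell}C^{\chi-12}E
\]
has total degree $g+i$, and $\coef{G_\Delta(g)}=P_{g,i}(\iota_\Delta,\ell_\Delta,\chi_\Delta)$ for any smooth polygon with $\nu_\Delta>i$.
\end{cor}

For $\Delta_{a,b,n}$, the three inequalities above are thus replaced by $a>i$ and $b>i$, whatever the genus. The condition $\nu_\Delta>i$ cannot be weakened to $\nu_\Delta\ge i$, in any genus.

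\begin{prop}\label{prop:sharp}
Let $g\ge0$ and $i\ge2$. If $\Delta=\Delta_{i,b,0}$ with $b$ large enough, then $\coef{G_\Delta(g)}\ne P_{g,i}(\iota_\Delta,\ell_\Delta,\chi_\Delta)$.
\end{prop}

We now remove the smoothness assumption. A \emph{corner} of $\Delta$ is its tangent cone at a vertex, considered up to $GL_2(\Z)$.

\begin{thm}\label{thm:sing}
To each corner $\kappa$ is attached a series $C_\kappa$, equal to $C$ if $\kappa$ is smooth, with the following property. Fix a complete fan and an integer $N$. If $\Delta$ has this normal fan and long enough edges, then
\[
Z_\Delta\equiv A^{\iota}\,B^{\ell}\,C^{-12}E\prod_{\kappa\text{ corner of }\Delta}C_\kappa \mod x^N .
\]
For $\Delta=\Delta_{a,0,n}$ this holds with $N=a-1$. If $\kappa$ gives a singularity of type $A_{k-1}$, then $C_\kappa=C^k\,p(q^k)/p(q)^k$.
\end{thm}

In particular, for any fan, $\coef{G_\Delta(g)}$ is polynomial in the lengths of the edges, in a range that does not depend on $g$.

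\subsection{Connection to the Göttsche conjecture and to quasi-modular forms}
The number of $\delta$-nodal curves in a sufficiently ample linear system is given by the Göttsche--Yau--Zaslow formula \cite{Got,Tze}. This formula involves quasi-modular forms and two further series $B_1$ and $B_2$. Liu and Osserman \cite{LO} expressed these two series as sums over templates, but to our knowledge no closed form was known for either. Göttsche and Shende \cite{GS} conjectured a refinement of the formula, which Block and Göttsche \cite{BG} related to $G_\Delta(\iota-\delta)$. For fixed $\delta$, polynomiality and multiplicativity results were proved for $h$-transverse polygons in \cite{BG,GK,DN}. The corner factor for $A_{k-1}$ in Theorem \ref{thm:sing} is a refined counterpart of the correction terms of \cite{LO}, see also \cite{GK}.

Since Theorem \ref{thm:main} is uniform in $g$, it also covers the regime where $\delta$ is fixed. Regard now $x$ and $q$ as the variables, and set
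\[
\Gamma=\sum_{w,n\ge1}n\,[w]_x^2\,q^{wn},\qquad
\Theta=q\prod_{n\ge1}(1-q^n)^{20}(1-xq^n)^2(1-q^n/x)^2 .
\]

\begin{cor}\label{cor:GS}
Let $B_1=1/C$ and
\[
B_2=\exp\Big(\tfrac12\CT\log\sum_{w,n\ge1}w\,[w]_x^2\,[n]_\zeta^2\,q^{wn-1}\Big),
\]
and define $N^\delta(\iota,\ell,\chi)$ by
\[
\sum_{\delta\ge0}N^\delta\,\Gamma^\delta=\frac{(\Gamma/q)^{\iota+\ell}\,B_1^{12-\chi}\,B_2^{-\ell}}{\big(\Theta\,\partial_q\Gamma/q\big)^{1/2}} .
\]
Then $G_\Delta(\iota-\delta)=N^\delta(\iota,\ell,\chi)$ for any smooth polygon with $\nu_\Delta>\delta$.
\end{cor}

This is the formula of Göttsche and Shende, for the tropical refined invariants of all smooth toric surfaces. At $x=1$ it gives Göttsche's series
\[
B_2(q)=\exp\Big(\tfrac12\CT\log\sum_{w,n\ge1}w^3[n]_\zeta^2\,q^{wn-1}\Big)=1+5q+2q^2+35q^3-140q^4+\cdots .
\]

In the regime where $g$ is fixed, Blomme and Mével introduced the series
\[
AR_g=[u^g]\,A^{\iota}B^{\ell}C^{\chi-12}E
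\]
(defined there as an asymptotic of $Z_\Delta$). Let $X$ be a smooth toric surface, and recall that $K_X^2=12-\chi$. They conjectured \cite[Conjecture 1.1]{BlM} that $p(x)^{-\chi}AR_g$ is a polynomial of degree at most $g$ in $\iota$ and $\ell$, whose coefficients are quasi-modular forms in $x$. They proved this for $g\le1$ in the $h$-transverse case, and studied the analogous question for abelian surfaces in \cite{BlM2}. Put
\[
S_1=\sum_{w,n\ge1}w\,x^{wn},\qquad S_1'=x\frac{dS_1}{dx},\qquad S_2=\sum_{w,n\ge1}w^2x^{wn}.
\]
The first two series are quasi-modular, and the third one is not.

\begin{thm}\label{thm:BM}
The series $p(x)^{-\chi}AR_g$ is a polynomial of degree at most $g$ in $\iota$ and $\ell$, and
\[
p(x)^{-\chi}AR_2=\binom\iota2-(12\iota+2\ell-6)S_1+72S_1^2+6S_1'+K_X^2\,(S_1'+S_2).
\]
The quasi-modularity conjecture holds in genus $2$ if and only if $K_X^2=0$. In each genus $g\ge3$, it fails for every $X$.
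\end{thm}

Several questions remain open. We have no formula for $C$ as short as the one for $B$. For singular polygons other than $\Delta_{a,0,n}$, we do not know the optimal range. We do not compare $G_\Delta(g)$ with the $\chi_y$-genera of \cite{GS}, and we do not consider the Göttsche--Schroeter invariants also studied in \cite{BJP}.

\subsection{Some explicit computations}
\begin{exa}
Modulo $x^2$, one finds
\begin{align*}
A&\equiv(1+u)\Big(1-\frac{2u^3x}{(1+u)^3}\Big), & B&\equiv1-\frac{u^2(2+u)x}{(1+u)^3},\\
C&\equiv1+\frac{(1+3u+u^2)x}{(1+u)^3}, & E&\equiv1+\frac{12x}{1+u}+\frac{2u^3x}{(1+u)^3}.
\end{align*}
This recovers the codegree $1$ formula of \cite{BlM}. Lemma \ref{lem:exp} below recovers the formulas $AR_0=p(x)^\chi$ and $AR_1=p(x)^\chi(\iota-12S_1)$ of \cite{Mev,BlM}.
\end{exa}

\begin{exa}
For $\Delta_4$ one has $\nu=3$, and Theorem \ref{thm:BM} gives $AR_2\equiv3-21x-18x^2$ modulo $x^3$. Dividing by $(1-x)^{14}$ gives $G_{\Delta_4}(2)=3x+21+3x^{-1}$, as in \cite{BJP}. In the same way, $G_{\Delta_{3,3,0}}(2)=6x^2+64x+256+64x^{-1}+6x^{-2}$.
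\end{exa}

\subsection{Method and outline of the paper}
In Section \ref{sec:paths} we use Mikhalkin's lattice paths to show that two parts of a polygon separated by a band of height $N$ contribute independently to $Z_\Delta$ modulo $x^N$. This allows us to blow down. The idea of reaching all polygons through blow-ups was suggested in \cite{BlM}, where a Caporaso--Harris formula was proposed for this purpose.

In Section \ref{sec:floor} we treat trapezoids and triangles with floor diagrams. Instead of using templates, we write $Z_\Delta$ as a multivariate residue, as in Lagrange--Good inversion. A Toeplitz determinant appears, and gives $B$. Taking logarithms to isolate local contributions is an idea of \cite{BCK,Liu}.

Section \ref{sec:univ} proves universality. Up to this point the arguments are combinatorial, and they give everything except the closed formula for $E$. This formula is proved in Section \ref{sec:hilb}, by expressing the universal series as integrals on Hilbert schemes of points and comparing with K3 surfaces. Section \ref{sec:small} contains the expansions in small genus.

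\section{Lattice paths}\label{sec:paths}

\subsection{Refined invariants via lattice paths}
A tropical curve counted in $G_\Delta(g)$ is dual to a subdivision of $\Delta$ into $\ell+2g-2$ triangles, of areas $m_k/2$, and parallelograms, of total area $\pi$. Its multiplicity is $\prod_k[m_k]_x$. Pick's formula gives $\sum_k(m_k-1)/2=\iota-g-\pi$. Hence the curve contributes
\begin{equation}\label{eq:weight}
u^g\,x^\pi\prod_k(1-x^{m_k})
\end{equation}
to $Z_\Delta$.

We order $\Z^2$ by height, and from left to right at equal height. A \emph{path} is a subset $\gamma$ of $\Delta\cap\Z^2$, run through in increasing order. The integer points of $\partial\Delta$ form two paths from the smallest to the largest point, $\partial^-$ on the left and $\partial^+$ on the right. Let $\gamma$ have both endpoints on $\partial^\pm$. A point $v$ of $\gamma$, with predecessor $v'$ and successor $v''$, is a \emph{$\pm$-turn} if the triangle $v'vv''$ is non-degenerate and lies on the same side of $\gamma$ as $\partial^\pm$.

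If $\gamma$ has no $\pm$-turn, we set $\mu_\pm(\gamma)=1$ when $\gamma$ is a portion of $\partial^\pm$, and $\mu_\pm(\gamma)=0$ otherwise. If $v$ is the first $\pm$-turn and $m/2$ is the area of $v'vv''$, we set
\[
\mu_\pm(\gamma)=(1-x^m)\,\mu_\pm(\gamma\setminus\{v\})+x^m\,\mu_\pm\big((\gamma\setminus\{v\})\cup\{v'+v''-v\}\big).
\]
The last term is omitted if $v'+v''-v\notin\Delta$.

Mikhalkin's proof of \cite[Theorem 2]{Mik} gives the following. Run the two recursions on the paths with $\ell+g$ points that join the extreme points of $\Delta$. The subdivisions so obtained are exactly those dual to the possibly reducible tropical curves of genus $g$ through a suitable generic configuration, each curve occurring once. Thus
\[
Z^\bullet_\Delta=\sum_\gamma w(\gamma),\qquad w(\gamma)=u^{|\gamma|-\ell}\mu_+(\gamma)\mu_-(\gamma),
\]
summed over the paths joining the extreme points, is the sum of \eqref{eq:weight} over possibly reducible curves.

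\begin{lemma}\label{lem:red}
One has $Z^\bullet_\Delta\equiv Z_\Delta$ modulo $x^N$ if $\Delta$ is smooth with $\nu_\Delta\ge N$, and also if all edges of $\Delta$ have length at least $2N$.
\end{lemma}
\begin{proof}
A reducible curve is the union of two curves with Newton polygons $D_1$ and $D_2$, possibly segments, such that $\Delta=D_1+D_2$. By the tropical Bernstein theorem, $\pi$ is at least the mixed area
\[
\MV=\operatorname{Area}(\Delta)-\operatorname{Area}(D_1)-\operatorname{Area}(D_2).
\]
We show that $\MV\ge N$. For $\Delta_d$, one has $\MV=d_1d_2\ge d-1$. In the other cases, put an edge of $\Delta$ horizontally at the bottom. Let $b_k$, $t_k$ and $h_k$ be the bottom length, top length and height of $D_k$. Note that $h_1+h_2\ge N$. If $h_2=0$, then $\MV=b_2h_1\ge N$. So we may assume that $h_1,h_2\ge1$.

If $b_1+b_2\ge2N$, say $b_1\ge N$, then $\MV\ge b_1h_2\ge N$ by monotonicity of mixed areas. If $\Delta$ is smooth and is not a triangle, its toric surface is a blow-up of a Hirzebruch surface \cite[\S2.5]{Ful}. So we can arrange that $\Delta$ also has a horizontal top edge. Replace $D_k$ by the trapezoid spanned by its bottom and top. The sum of the two trapezoids contains a trapezoid with bases $b_1+b_2$ and $t_1+t_2$, and height $h_1+h_2$. Hence
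\[
2\MV\ge(b_1+t_1)h_2+(b_2+t_2)h_1\ge2N.\qedhere
\]
\end{proof}

We write $\gamma_{\le v}$, $\gamma_{\ge v}$ and $\gamma_{[v,v']}$ for the obvious portions of $\gamma$.

\begin{lemma}\label{lem:mu}
Let $\gamma$ be a path with endpoints on $\partial^\pm$.
\begin{enumerate}
\item $\mu_\pm(\gamma)$ depends on $\Delta$ only through its part lying between the endpoints of $\gamma$.
\item If $v\in\gamma\cap\partial^\pm$, then $\mu_\pm(\gamma)=\mu_\pm(\gamma_{\le v})\,\mu_\pm(\gamma_{\ge v})$.
\item If $\gamma$ misses $k$ points of $\partial^\pm$ lying between its endpoints, then $x^k$ divides $\mu_\pm(\gamma)$.
\item If the endpoints of $\gamma$ are consecutive on $\partial^\pm$, then $\mu_\pm(\gamma)\equiv1$ modulo $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
The point $v'+v''-v$ lies between $v'$ and $v''$, which gives (1). By convexity, a point of $\partial^\pm$ is never a $\pm$-turn. So the recursion treats the two sides of such a point one after the other, which gives (2). Only the second term of the recursion adds a point to the path. It adds a single one and carries a factor $x^m$ with $m\ge1$, which gives (3). At $x=0$ the recursion deletes turns until none is left. In case (4) it then ends with the primitive boundary segment.
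\end{proof}

\subsection{Exchange across a band}
A \emph{band of length $m$} is an integer trapezoid with horizontal bases of positive length, whose two lateral sides both have integer length $m$. The integer points $l_0,\dots,l_m$ and $r_0,\dots,r_m$ of these sides come in pairs of equal height. The band is \emph{unit} if its height is $m$.

\begin{prop}\label{prop:exchange}
Let $\Delta_{\alpha\beta}$, with $\alpha,\beta\in\{1,2\}$, be four convex integer polygons whose parts between two given horizontal lines equal the same band $R$. Suppose that the part below $R$ depends only on $\alpha$, and that the part above $R$ depends only on $\beta$; these parts may be empty. If $R$ is a unit band of length $N$, or any band of length $2N$, then
\[
Z^\bullet_{\Delta_{11}}Z^\bullet_{\Delta_{22}}\equiv Z^\bullet_{\Delta_{12}}Z^\bullet_{\Delta_{21}}\mod x^N .
\]
\end{prop}
\begin{proof}
We define $N$ disjoint sets of boundary points $\Pi_1,\dots,\Pi_N$, and a factor $\varepsilon_k(\gamma)$ for each path $\gamma$ containing $\Pi_k$. In the first case we take $\Pi_k=\{r_{k-1},l_k\}$ and $\varepsilon_k=1$. In the second case we take
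\[
\Pi_k=\{l_{2k-2},r_{2k-2},l_{2k-1},r_{2k-1}\},\qquad
\varepsilon_k(\gamma)=\mu_-(\gamma_{[l_{2k-2},l_{2k-1}]})\,\mu_+(\gamma_{[r_{2k-2},r_{2k-1}]}).
\]
In both cases $\varepsilon_k\equiv1$ modulo $x$, by Lemma \ref{lem:mu}(4).

For $U\subset\{1,\dots,N\}$, let $Z^U_{\alpha\beta}$ be the sum of $w(\gamma)/\prod_{k\in U}\varepsilon_k(\gamma)$ over the paths of $\Delta_{\alpha\beta}$ that contain $\Pi_k$ for all $k\in U$. Thus $Z^\emptyset_{\alpha\beta}=Z^\bullet_{\Delta_{\alpha\beta}}$.

Suppose that $k\in U$. Put $(r,l)=(r_{k-1},l_k)$ in the first case, and $(r,l)=(r_{2k-2},l_{2k-1})$ in the second. In the first case there is no integer point of the polygon between $r$ and $l$. By Lemma \ref{lem:mu}(1) and (2), $\mu_+(\gamma)\mu_-(\gamma)/\varepsilon_k(\gamma)$ is in both cases a function of $(\alpha,\gamma_{\le r})$ times a function of $(\beta,\gamma_{\ge l})$. Each other $\varepsilon_{k'}$ depends only on $\gamma_{\le r}$ or only on $\gamma_{\ge l}$. Finally $\ell$ is a function of $\alpha$ plus a function of $\beta$. Hence $Z^U_{\alpha\beta}$ is a function of $\alpha$ times a function of $\beta$, and
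\begin{equation}\label{eq:rank}
Z^U_{11}Z^U_{22}=Z^U_{12}Z^U_{21}\qquad\text{for }U\ne\emptyset.
\end{equation}

On the other hand,
\[
\sum_U(-1)^{|U|}Z^U_{11}Z^U_{22}=\sum_{\gamma,\gamma'}w(\gamma)w(\gamma')\prod_{k:\ \Pi_k\subset\gamma\cap\gamma'}\Big(1-\frac1{\varepsilon_k(\gamma)\varepsilon_k(\gamma')}\Big).
\]
Each $k$ with $\Pi_k\subset\gamma\cap\gamma'$ brings a factor $x$ to the product. Each other $k$ brings a factor $x$ to $w(\gamma)w(\gamma')$, by Lemma \ref{lem:mu}(3). So this sum is divisible by $x^N$. The same holds for $Z^U_{12}Z^U_{21}$, and we conclude by subtracting and using \eqref{eq:rank}.
\end{proof}

\section{Floor diagrams}\label{sec:floor}

\subsection{A generating function}
In this section, $\Delta$ has height $a$, its left side is vertical, and its width $\beta_j$ at height $j$ is an integer, non-increasing in $j$. Thus $\ell=2a+\beta_0+\beta_a$ and $\iota=\sum_{0<j<a}(\beta_j-1)$. We use these formulas to define $\ell$ and $\iota$ for any sequence $\beta=(\beta_0,\dots,\beta_a)$.

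Recall from \cite{BM,BGF}, see also \cite[Theorem 2.7]{BJP}, that $G_\Delta(g)$ counts connected marked floor diagrams of genus $g$, with multiplicity $\prod[w]_x^2$, where $w$ runs over the weights of the elevators. We describe these diagrams as follows. Number the floors $1,\dots,a$ in the order of the marking. They cut the marking into \emph{gaps} $0,\dots,a$. An elevator from floor $s$ to floor $t+1$ \emph{occupies} the gaps $s,\dots,t$, \emph{crosses} the floors $s+1,\dots,t$, and has its mark in one of the gaps that it occupies. Sources have $s=0$, sinks have $t=a$, and both have weight $1$. A marked diagram is then the choice, in each gap, of the sequence of triples $(s,t,w)$ of the elevators marked there.

Let $\beta'_j$ be the total weight occupying the gap $j$. The divergence condition says that $\beta'_0=\beta_0$, and that the differences $\beta'_{j-1}-\beta'_j$ are a rearrangement of the $\beta_{j-1}-\beta_j$. There are $a-1+g$ bounded elevators, and
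\[
\sum_{0<j<a}\beta_j'=\sum_{\text{bounded}}w+\sum_{\text{all}}w(t-s).
\]
It follows that the diagram contributes to $Z_\Delta$ the term
\[
u^g\,x^{\sum_j(\beta_j-\beta'_j)}\prod_{\text{all}}x^{w(t-s)}\prod_{\text{bounded}}(1-x^w)^2\prod_{\text{unbounded}}(1-x).
\]

We introduce a variable $z_j$ for each gap and a variable $\xi_k$ for each floor. Put $\phi_{0,a}=0$ and
\[
\phi_{s,t}=\begin{cases}\sum_{w\ge1}(1-x^w)^2(\xi_{s+1}\cdots\xi_t\,z_s\cdots z_t)^w&\text{if }0<s\le t<a,\\
(1-x)\,\xi_{s+1}\cdots\xi_t\,z_s\cdots z_t&\text{if either }s=0\text{ or }t=a.\end{cases}
\]
Define
\[
F_j=\sum_{s\le j\le t}\phi_{s,t},\qquad W(\beta)=u^{1-a-\beta_0-\beta_a}\,[z_0^{\beta_0}\cdots z_a^{\beta_a}]\prod_{j=0}^a\frac1{1-uF_j}.
\]
In all congruences modulo a power of $x$, it is understood that $\xi_k=x$ for all $k$.

\begin{lemma}\label{lem:W}
One has $Z_\Delta\equiv\sum_{\beta'}x^{\sum_j(\beta_j-\beta_j')}W(\beta')$ modulo $x^{\beta_a}$, where $\beta'$ runs over the rearrangements above. If $\Delta=\Delta_{a,0,n}$, then $Z_\Delta\equiv W(\beta)$ modulo $x^{a-1}$.
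\end{lemma}
\begin{proof}
The right-hand side counts the same diagrams as $Z_\Delta$, together with disconnected ones. In a disconnected diagram, let $j+1$ be the first floor that is not in the component of floor $1$. Every elevator occupying the gap $j$ crosses floor $j$ or floor $j+1$. So the diagram has order at least $\beta'_j\ge\beta_a$ in $x$.

For $\Delta_{a,0,n}$, the floor $j+1$ has positive divergence and is the lowest of its component. So it receives a source, which also crosses the floors $1,\dots,j-1$. The order is then at least $\beta_j+j-1\ge a-1$.
\end{proof}

\subsection{A residue formula}
At $x=\xi=0$, the series $F_j$ reduces to $F_j^0=z_j/(1-z_j)$ for $0<j<a$, and to $F_j^0=z_j$ for $j=0,a$. Hence the system $F_0=\dots=F_a=1/u$ has a unique solution $(z_{a,0},\dots,z_{a,a})$ in $\Q(u)[[x,\xi]]$. Let $J$ be the matrix $(z_k\,\partial F_j/\partial z_k)$ evaluated at this solution, and define
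\[
\widehat W(\beta)=\frac{u^{-\ell}}{\det J}\prod_{j=0}^az_{a,j}^{-\beta_j}.
\]
Both $W(\beta)$ and $\widehat W(\beta)$ have constant term $(1+u)^\iota$.

\begin{lemma}\label{lem:res}
The monomial $x^e\xi_1^{k_1}\cdots\xi_a^{k_a}$ has the same coefficient in $W(\beta)$ and in $\widehat W(\beta)$, provided that
\begin{equation}\label{eq:stable}
\beta_j>e+k_j+k_{j+1}
\end{equation}
for all $j$, where $k_0=k_{a+1}=0$.
\end{lemma}
\begin{proof}
Both coefficients are rational in $u$, so we may fix a real number $u>0$. Let $z^0_j$ be the zero of $1-uF_j^0$. Expand $\prod_j(1-uF_j)^{-1}$ in powers of the $F_j-F_j^0$. In each monomial of one of these differences, the degree in $z_j$ is at most the total degree in $x$, $\xi_j$ and $\xi_{j+1}$. So the coefficient of $x^e\xi^k$ is a finite linear combination of products
\[
\prod_jz_j^{d_j}(1-uF_j^0)^{-m_j}\qquad\text{with }0\le d_j\le e+k_j+k_{j+1}<\beta_j.
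\]
The form $z_j^{d_j-\beta_j-1}(1-uF_j^0)^{-m_j}dz_j$ is regular at infinity, and its only poles are $0$ and $z_j^0$. Therefore, on this coefficient, extracting $z^\beta$ amounts to integrating
\[
\Big(\frac{-1}{2\pi\mathrm i}\Big)^{a+1}\prod_j\frac{z_j^{-\beta_j-1}\,dz_j}{1-uF_j}
\]
over a small torus centred at $z^0$. For small complex $x$ and $\xi$, the expansion converges on this torus, and the functions $1-uF_j$ have a single common zero in the polydisc, which is simple. The integral is given by the residue at this zero, and equals $\prod_jz_{a,j}^{-\beta_j}/\det(uJ)$.
\end{proof}

In the next lemma, $\log f$ stands for the logarithm of $f$ divided by its constant term.

\begin{lemma}\label{lem:local}
There are decompositions
\[
\log W=\sum_I\omega_I,\quad \log\widehat W=\sum_I\widehat\omega_I,\quad \log z_{a,j}=\sum_{I\ni j}c_{I,j},\quad\log\det J=\sum_Id_I,
\]
indexed by the intervals of gaps $I=[s,t]$, with the following properties.
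\begin{enumerate}
\item A term of index $I$ is divisible by $\xi_{s+1}\cdots\xi_t$ and involves no other $\xi_k$.
\item Up to a shift of indices, it depends only on the length of $I$ and on whether $s=0$ and whether $t=a$. In addition, $\omega_I$ and $\widehat\omega_I$ depend on $\beta|_I$, and $c_{I,j}$ depends on $j-s$.
\item A monomial satisfying \eqref{eq:stable} for all $j\in I$ has the same coefficient in $\omega_I$ and $\widehat\omega_I$.
\end{enumerate}
\end{lemma}
\begin{proof}
When $\xi_k=0$, the $F_j$ with $j<k$ and those with $j\ge k$ involve disjoint sets of variables $z$ and $\xi$. Then $W$, $\widehat W$ and $\det J$ factor accordingly, and $z_{a,j}$ depends only on its own side. Hence the $\xi_k$ occurring in a monomial of one of the logarithms have consecutive indices. We let the term of index $I$ collect the monomials that involve exactly $\xi_{s+1},\dots,\xi_t$. For $s=t$, it is the logarithm of the factor of the gap $s$ at $\xi=0$.

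This term can be computed after setting $\xi_s=\xi_{t+1}=0$ and keeping only the gaps in $I$, which gives (2). The proof of Lemma \ref{lem:res} applies to this subsystem. Since the set of monomials satisfying \eqref{eq:stable} is closed under taking divisors, we get (3).
\end{proof}

The decomposition of $\log z_{a,j}$ holds, with the same terms, in two other systems. The first has gaps indexed by $\Z_{\ge0}$ and no sinks; at $\xi=x$ it is \eqref{eq:half}. The second has gaps indexed by $\Z$ and neither sources nor sinks. At $\xi=x$ its solution is constant equal to $Q$. Indeed a gap lies in $n$ intervals of $n$ gaps, so that each $F_j$ becomes $\tau$. Comparing these two systems shows that $z_j\equiv Q$ modulo $x^j$, where $z_j$ denotes from now on the solution of \eqref{eq:half}.

\begin{prop}\label{prop:hatW}
There exists $Y\in1+x\Q(u)[[x]]$ such that, for all $a$ and $\beta$,
\[
\widehat W(\beta)\equiv A^\iota B^\ell\,Y\prod_{j=0}^a\Big(\frac{z_j}Q\Big)^{\beta_0+\beta_a-\beta_j-\beta_{a-j}}\mod x^a .
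\]
\end{prop}
\begin{proof}
By Lemma \ref{lem:local}, an interval containing both $0$ and $a$ contributes $0$ modulo $x^a$. Compare the other intervals containing $j$ in the finite system, in \eqref{eq:half}, in its mirror image, and in the system indexed by $\Z$. This gives
\[
z_{a,j}\equiv z_jz_{a-j}/Q\mod x^a.
\]
Next, for $n\le a$ there are $a-n$ intervals of $n$ gaps in $[1,a-1]$, and for $n>a$ such intervals contribute $0$ modulo $x^a$. Hence $\det J\equiv J_0J_1^a$ modulo $x^a$, for two series $J_0$ and $J_1$ independent of $a$.

To find $J_1$, fix $N$, work modulo $x^N$ and let $a$ grow. The matrix $J$ is diagonal modulo $x$, and $J_{jk}\equiv0$ for $|j-k|\ge N$. Outside a bounded number of rows at each end, one has
\[
J_{jk}\equiv\sum_{w,n\ge1}w\,x^{w(n-1)}(1-x^w)^2Q^{wn}\max(n-|j-k|,0)=[\zeta^{j-k}]\,\sigma(\zeta),
\]
and the remaining rows do not depend on $a$. Expand $\log\det J$ as the trace of $\log J$. All but boundedly many diagonal entries equal $\CT\log\sigma$, as in Szegő's limit theorem. So $J_1=\exp\CT\log\sigma$, that is $u^2QJ_1=B^{-2}$.

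Put $\widetilde B^{-1}=uQ\prod_{j\ge0}(z_j/Q)$ and $Y=Q/J_0$. Since $\sum_j\beta_j=\iota+a-1+\beta_0+\beta_a$, we obtain the stated formula with $B^{2a}\widetilde B^{\beta_0+\beta_a}$ in place of $B^\ell$. By Lemmas \ref{lem:W} and \ref{lem:res}, a rectangle with sides $a,b\ge N$ therefore satisfies
\[
Z_\Delta\equiv A^\iota B^{2a}\widetilde B^{2b}\,Y\mod x^N.
\]
Exchanging $a$ and $b=a+1$ gives $\widetilde B^2\equiv B^2$ modulo $x^N$, for all $N$. Both $B$ and $\widetilde B$ are $1$ modulo $x$, so they are equal. Finally $Y\equiv 1$ modulo $x$, because $\widehat W\equiv(1+u)^\iota$.
\end{proof}

\subsection{Trapezoids, triangles and pentagons}
\begin{prop}\label{prop:base}
\begin{enumerate}
\item If $b\ge1$, then $Z_{\Delta_{a,b,n}}\equiv A^\iota B^\ell Y$ modulo $x^{\min(a,b)}$.
\item For each $n\ge1$, there is a series $Y_n$ such that $Z_{\Delta_{a,0,n}}\equiv A^\iota B^\ell Y_n$ modulo $x^{a-1}$ for all $a$.
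\item Let $\Delta$ have height $a=2m$ and widths $\beta_j=b-k\max(0,j-m)$, with $k\ge1$. If $m\ge2N$ and $\beta_a\ge N$, then
\[
Z_\Delta\equiv A^\iota B^\ell\,Y\,p(q^k)\,\big(C/p(q)\big)^k\mod x^N.
\]
\end{enumerate}
\end{prop}
\begin{proof}
In (1) and (2) one has $\beta_j+\beta_{a-j}=\beta_0+\beta_a$, so $\widehat W\equiv A^\iota B^\ell Y$ modulo $x^a$. Then (1) follows from Lemmas \ref{lem:W} and \ref{lem:res}.

For (2), it is enough to show that $\log(W/\widehat W)=\sum_I(\omega_I-\widehat\omega_I)$ takes the same value modulo $x^{a-1}$ for the heights $a$ and $a+1$. By Lemma \ref{lem:local}(2), the intervals in $[1,a]$ for the first triangle match those in $[2,a+1]$ for the second. Any other interval $I=[s,t]$ satisfies $\beta_{s+r}\ge a-r$ for all $r$. Consider a monomial of total degree at most $a-2$ in $\omega_I$ or $\widehat\omega_I$, and let $j=s+r\in I$. The monomial is divisible by $\xi_{s+1}\cdots\xi_{j-1}$, so
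\[
e+k_j+k_{j+1}\le a-2-(r-1)<\beta_j.
\]
Thus $\omega_I\equiv\widehat\omega_I$ modulo $x^{a-1}$ by Lemma \ref{lem:local}(3).

In (3), the rearrangements $\beta'$ correspond to the partitions $\lambda$ contained in a square of size $m$. The difference $\beta_j-\beta'_j$ is $k$ times the number of boxes of $\lambda$ on the diagonal $j-m$. Modulo $x^N$, only the partitions with $|\lambda|<N$ matter, and only the factors with $j<N$ matter in Proposition \ref{prop:hatW}. For these, $\beta_0+\beta_a-\beta'_j-\beta'_{a-j}=-kj$. Hence
\[
x^{k|\lambda|}W(\beta')\equiv q^{k|\lambda|}A^\iota B^\ell\,Y\prod_j(Q/z_j)^{kj},
\]
and we sum over $\lambda$.
\end{proof}

\section{Universality}\label{sec:univ}
We set $E'=YC^8$ and $\Omega_\Delta=A^\iota B^\ell C^{\chi-12}E'$. In this section we prove the results with $E'$ in place of $E$. The equality $E'=E$ is proved in Section \ref{sec:hilb}.

\subsection{Smooth polygons}
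\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $C'=Y/Y_1$ and fix $N\ge1$. We prove by induction on $\chi$ that
\begin{equation}\label{eq:ind}
Z_\Delta\equiv A^\iota B^\ell\,Y\,C'^{\,\chi-4}\mod x^N
\end{equation}
for every smooth polygon with $\nu_\Delta\ge N$. By \cite[\S2.5]{Ful}, a smooth polygon with $\chi\le4$ is equivalent to some $\Delta_d$, or to some $\Delta_{a,b,n}$ with $b\ge1$. These cases are covered by Proposition \ref{prop:base}.

If $\chi\ge5$, then by the same reference some edge corresponds to a $(-1)$-curve. Let $m\ge N$ be its length. In suitable coordinates, this edge is $[(0,m),(m,m)]$, and the two adjacent edges go up in the directions $(0,1)$ and $(1,1)$. They have length at least $N$, so the part $R$ of $\Delta$ between the heights $m$ and $m+N$ is a unit band of length $N$. Let $T$ be the triangle with vertices $(0,0)$, $(0,m)$ and $(m,m)$. The polygons $\Delta\cup T$, $R$ and $R\cup T$ are smooth, satisfy $\nu\ge N$, and have $\chi-1$, $4$ and $3$ vertices respectively. Proposition \ref{prop:exchange} and Lemma \ref{lem:red} give
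\[
Z_\Delta\,Z_{R\cup T}\equiv Z_{\Delta\cup T}\,Z_R\mod x^N.
\]
The right-hand side of \eqref{eq:ind} satisfies the same relation, because each of $\iota$, $\ell$ and $\chi$ satisfies its additive version. Since $Z_{R\cup T}$ is invertible in $\Q(u)[[x]]$, this proves \eqref{eq:ind}.

The pentagons of Proposition \ref{prop:base}(3) with $k=1$ are smooth. Comparing with \eqref{eq:ind} gives $C'=C$.
\end{proof}

The polynomial $Z_\Delta$ has degree at most $\iota$ in $u$, so the coefficients of $Z_\Delta/(1+u)^\iota$ lie in $\Q[(1+u)^{-1}]$. For each $N$, the vectors $(\iota,\ell,\chi,1)$ of the rectangles and triangles $\Delta_d$ with $\nu\ge N$ span $\Q^4$. Taking logarithms in Theorem \ref{thm:main}, we get
\begin{equation}\label{eq:ring}
\frac A{1+u},\ B,\ C,\ E'\ \in\ 1+x\,\Q[(1+u)^{-1}][[x]].
\end{equation}
So these series can be expanded both at $u=0$ and at $u=\infty$.

\begin{proof}[Proof of Corollary \ref{cor:poly}]
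Only the degree remains to be checked. By Lemma \ref{lem:exp} below, the logarithm of $(1-x)^{-\ell}A^\iota B^\ell C^\chi$ is linear in $(\iota,\ell,\chi)$, and equals $\iota u+(\ell+\chi)x$ up to terms of degree at least $2$ in $(u,x)$. So the homogeneous part of highest degree of $P_{g,i}$ is $\iota^g(\ell+\chi)^i/(g!\,i!)$.
\end{proof}

\subsection{Sharpness}
\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $a=i$ and $b>a$. Then $Z_\Delta\equiv\widehat W$ modulo $x^{a+1}$, and $\widehat W\equiv\Omega_\Delta$ modulo $x^a$. As functions of $b$, the series $\widehat W$ and $\Omega_\Delta$ are geometric progressions, with ratios $V=(u^2\prod_jz_{a,j})^{-1}$ and $V_0=A^{a-1}B^2$. Hence
\[
Z_\Delta-\Omega_\Delta\equiv x^a(1+u)^{\iota}\,(cb+c')\mod x^{a+1},\qquad c=[x^a]\log(V/V_0),
\]
where $c$ and $c'$ do not depend on $b$. They are regular at $u=0$, by \eqref{eq:ring}.

Take $uz_0$, $z_1,\dots,z_{a-1}$, $uz_a$ as unknowns. For $0<j<a$, the equation $F_j=1/u$ takes the form
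\begin{equation}\label{eq:reg}
1-(1+u)z_j=(1-z_j)\,u(F_j-F_j^0),
\end{equation}
where $u(F_j-F_j^0)$ is a multiple of $x$ with coefficients polynomial in $u$ and in the unknowns. So the solution is regular at $u=0$, where $z_{a,j}=1$ for $0<j<a$. The two extreme equations then give $uz_{a,0}=uz_{a,a}=(1-x^a)^{-1}$. Thus $V=(1-x^a)^2$ at $u=0$, while $V_0=1$ by Lemma \ref{lem:exp}. So $c(0)=-2$.

Now $\coef{G_\Delta(g)}-P_{g,i}=[u^g](1+u)^{(a-1)(b-1)}(cb+c')$. This is a polynomial in $b$ with leading term $-2(a-1)^gb^{g+1}/g!$, which is not zero.
\end{proof}

\subsection{Singular polygons}
\begin{proof}[Proof of Theorem \ref{thm:sing}]
Put $D_\Delta=Z_\Delta/\Omega_\Delta$, and fix $N$ and a singular corner $\kappa$. Dilating a toric resolution, we get a convex chain of integer segments of length at least $2N$, which cuts off the vertex of $\kappa$ and creates only smooth corners. Choose coordinates in which the two primitive generators of $\kappa$ have the same positive height. Above the chain, choose a horizontal slice of $\kappa$ that is a band of length $2N$. Let $T$ be the triangle formed by this band and the part of $\kappa$ below it, and let $T'$ be its truncation along the chain.

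Suppose that $\Delta$ has the corner $\kappa$ and long enough edges, and let $\Delta'$ be its truncation along the same chain. The four polygons $\Delta$, $\Delta'$, $T$, $T'$ have edges of length at least $2N$. By Proposition \ref{prop:exchange} and Lemma \ref{lem:red},
\[
D_\Delta/D_{\Delta'}\equiv D_T/D_{T'}\mod x^N.
\]
The right-hand side does not depend on $\Delta$, and we call it $D_{\kappa,N}$. Truncating the singular corners one at a time and applying Theorem \ref{thm:main}, we get $D_\Delta\equiv\prod_\kappa D_{\kappa,N}$ modulo $x^N$.

There are polygons with arbitrarily long edges whose only singular corner is $\kappa$: resolve the other two corners of $T$ and dilate. Hence $D_{\kappa,N}$ modulo $x^N$ does not depend on the choices, and converges to a series $D_\kappa$ as $N$ grows. We set $C_\kappa=CD_\kappa$.

The range for $\Delta_{a,0,n}$ follows from Proposition \ref{prop:base}(2), the series $Y_n$ being determined by large values of $a$. The pentagon of Proposition \ref{prop:base}(3) has four smooth corners and one corner of type $A_{k-1}$, which gives the last formula.
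\end{proof}

\section{Hilbert schemes of points}\label{sec:hilb}

\subsection{The series $E$}
In this section we expand at $u=\infty$, in the variable $\tau=1/u$. For a vector bundle $V$ of rank $n$, put $e_\tau(V)=\sum_j\tau^{n-j}c_j(V)$. Let $L$ be a line bundle on a smooth projective surface $S$. Denote by $L^{[n]}$ the tautological bundle on the Hilbert scheme $S^{[n]}$, and by $T$ the tangent bundle of $S^{[n]}$. Define
\[
H_{S,L}=(1+\tau)^{\chi(L^{-1})}\sum_{n\ge0}x^n\int_{S^{[n]}}\frac{c(T^\vee)\,e_\tau(L^{[n]})}{e_{1+\tau}\big((L\otimes K_S)^{[n]}\big)}\ \in\Q[[\tau,x]].
\]

\begin{thm}\label{thm:hilb}
One has $E'=E$, and for any pair $(S,L)$
\[
H_{S,L}=(\tau A)^{\chi(L^{-1})}\,B^{-L\cdot K_S}\,C^{-K_S^2}\,E^{\chi(\cO_S)}.
\]
\end{thm}

If $(S,L)$ is defined by a smooth polygon, the four exponents are $\iota$, $\ell$, $\chi-12$ and $1$. So the universal series of Theorem \ref{thm:main} is $u^\iota H_{S,L}$.

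The proof follows the approach to nodal curves through stable pairs of \cite{KST,KT}, applied to the threefold $S\times\C$ as in \cite{MPT,Bou}. It relies on the following four known results. In the first two, $S$ is $\CP^2$ or $\CP^1\times\CP^1$, the ample line bundle $L$ has polygon $\Delta$, and $k=\ell+g-1$.

\begin{enumerate}
\item[(a)] With $x=e^{\mathrm i\hbar}$, one has
\begin{multline*}
\sum_{g'\ge g}\hbar^{2g'-2+\ell}\int_{[\overline M_{g',k}(S,L)]^{vir}}(-1)^{g'-g}\lambda_{g'-g}\prod_{j=1}^k\operatorname{ev}_j^*(\mathrm{pt})\\
=\big(2\sin(\hbar/2)\big)^{2g-2+\ell}\,G_\Delta(g).
\end{multline*}
This is due to Bousseau \cite{Bou} for relative invariants. For the absolute invariants used here, see \cite{DH} and also \cite{DN}.

\item[(b)] Let $\C^*$ scale the second factor of $S\times\C$, and insert $k$ times the pull-back of the point class of $S$. Let $\mathsf Z_{GW}$ be the equivariant disconnected Gromov--Witten series in the class $L$, with weights $\hbar^{2g'-2}$. Let $\mathsf Z_P$ be the series of stable pairs $\cO\to\mathcal F$, with weights $(-x)^{\chi(\mathcal F)}$. Then $x^{-\ell/2}\mathsf Z_P=(-\mathrm i\hbar)^\ell\,\mathsf Z_{GW}$ under $x=e^{\mathrm i\hbar}$, by the correspondence for toric threefolds \cite{MOOP,MPT}.

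\item[(c)] The coefficients of $H_{S,L}$ are universal polynomials in $L^2$, $L\cdot K_S$, $K_S^2$ and $c_2(S)$, by \cite[Theorem 4.1]{EGL}. As $H$ is multiplicative under disjoint unions, it follows as in \cite[Theorem 4.2]{EGL} that $\log H_{S,L}$ is linear in these four numbers.

\item[(d)] Let $S$ be a K3 surface with Picard group $\Z L$ and $L^2=2h-2$. Let $\mathcal P_n$ be the Hilbert scheme of $n$ points on the curves of $|L|=\CP^h$, which is smooth of dimension $n+h$. Let $\eta$ be the hyperplane class of $|L|$. Then
\[
\sum_nx^n\int_{\mathcal P_n}c(T_{\mathcal P_n})\,\eta^k=[Q^h]\,\frac{\tau^k}{\nabla},
\]
where $\tau$ and $\nabla$ are viewed as series in $Q$ and $x$. This is \cite[Theorem 6]{MPT}, with $y=x$ and $q=xQ$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:hilb}]
\textbf{Step 1.} Let $S$ be $\CP^2$ or $\CP^1\times\CP^1$, and let $g=\iota-\delta$. We claim that
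\begin{equation}\label{eq:claim}
[\tau^\delta]\,H_{S,L}=[u^g]\,Z_\Delta
\end{equation}
if $L$ is ample enough with respect to $\delta$. We have $k=\dim|L|-\delta$. For such $L$, all curves of $|L|$ through $k$ general points are reduced and irreducible. In particular, only connected domains contribute to $\mathsf Z_{GW}$.

Let $\mathfrak t$ be the character of $\C^*$ on the normal bundle of $S$, and specialize its weight to $-1$. By localization, $\hbar^\ell\mathsf Z_{GW}$ is $(-1)^{g-1}$ times the left-hand side of (a). Since $2\sin(\hbar/2)=\mathrm i\,x^{-1/2}(1-x)$, statements (a) and (b) give
\begin{equation}\label{eq:ZP}
\mathsf Z_P=x^{1-\iota}\,[u^g]\,Z_\Delta.
\end{equation}

We now compute $\mathsf Z_P$ by localization. Each insertion is the pull-back of the hyperplane class $\eta$ of $|L|$ under the support morphism. So only the part of the fixed locus lying over reduced irreducible curves matters. There, a fixed pair is scheme-theoretically supported on $S\times\{0\}$. By \cite[Proposition B.8]{PT}, the fixed locus with $\chi(\mathcal F)=1-\iota+n$ is then the relative Hilbert scheme $\mathcal P_n\subset S^{[n]}\times|L|$. It is the zero locus of a section of $L^{[n]}(1)$, and has dimension $n+\dim|L|$.

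In K-theory, one has $\mathcal F=\cO_S-\mathcal M$ with $\mathcal M=\mathcal I^\vee\otimes L^{-1}(-1)$, where $\mathcal I$ is the universal ideal sheaf. The virtual tangent bundle of the space of pairs on $S\times\C$ is
\[
\chi_S(\cO,\mathcal F)-\mathfrak t\,\chi_S(\mathcal F,\cO)-(1-\mathfrak t)\,\chi_S(\mathcal F,\mathcal F).
\]
Its fixed part has rank $1-\iota+n+L^2=n+\dim|L|$. So the virtual class of $\mathcal P_n$ is its fundamental class, which is $e_\eta(L^{[n]})$. By Serre duality, the moving part is
\[
\mathfrak t\big(\chi_S(\mathcal M,\mathcal M)-\chi_S(\cO,\mathcal M)\big)=\mathfrak t\Big(\cO-T-\cO(-1)^{\oplus\iota}+\big((L\otimes K_S)^{[n]}(1)\big)^\vee\Big).
\]
The inverse of its Euler class is
\[
(-1)^{1-\iota+n}\,\frac{(1+\eta)^\iota\,c(T^\vee)}{e_{1+\eta}\big((L\otimes K_S)^{[n]}\big)}.
\]
Integrating against $\eta^k$ extracts the coefficient of $\eta^\delta$. Hence $\mathsf Z_P=x^{1-\iota}[\tau^\delta]H_{S,L}$, and \eqref{eq:claim} follows from \eqref{eq:ZP}.

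\medskip
\noindent\textbf{Step 2.} By \eqref{eq:claim} and Section \ref{sec:univ}, the series $H_{S,L}$ and $\tau^\iota\Omega_\Delta$ agree up to any given order in $\tau$ and $x$, for all large enough rectangles and triangles $\Delta_d$. The vectors $(\iota,\ell,\chi-12,1)$ of these polygons span $\Q^4$. By (c), the formula of the theorem therefore holds for every pair $(S,L)$, with $E'$ in place of $E$.

\medskip
\noindent\textbf{Step 3.} Let $(S,L)$ be as in (d). Step 2 gives $H_{S,L}=(\tau/Q)^{h+1}E'^2$. On the other hand, $T\simeq T^\vee$ and $c(T_{\mathcal P_n})=(1+\eta)^{h+1}c(T)/e_{1+\eta}(L^{[n]})$. Note that $Q\,\partial\tau/\partial Q=\sigma(1)$. For $\delta\le h$, statement (d) and a change of variable in a residue give
\[
[\tau^\delta]H_{S,L}=[Q^h]\,\frac{\tau^{h-\delta}}\nabla=[\tau^\delta]\Big(\frac\tau Q\Big)^{h+1}\frac Q{\nabla\,\sigma(1)}.
\]
So $E'^2\equiv E^2$ modulo $\tau^{h+1}$ for all $h\ge2$. Both $E'$ and $E$ are $1$ modulo $x$, hence $E'=E$.
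\end{proof}

\subsection{Node polynomials}
\begin{proof}[Proof of Corollary \ref{cor:GS}]
Substituting $Q=q/x$ in the definitions, we get $\tau=(1-x)^2\Gamma/x$ and
\[
\tau A=(1-x)^2\,\frac\Gamma q,\qquad B=(1-x)\,\frac{\Gamma}{qB_2},\qquad E=\frac{(\Theta\,\partial_q\Gamma/q)^{-1/2}}{(1-x)^{2}},
\]
as well as
\[
\tau^\iota Z_\Delta=(1-x)^{2\iota+\ell-2}\sum_\delta G_\Delta(\iota-\delta)\,\Gamma^\delta.
\]
So $x^\delta N^\delta$ is a power series in $x$ with coefficients polynomial in $(\iota,\ell,\chi)$. By Theorem \ref{thm:main}, it is congruent to $x^\delta G_\Delta(\iota-\delta)$ modulo $x^{\nu_\Delta}$.

On a toric surface with $\chi\ge4$, the functions $\iota$ and $\ell$ are algebraically independent on the ample cone. So for each $N$, the triples $(\iota,\ell,\chi)$ of smooth polygons with $\nu\ge N$ are Zariski dense. It follows that $N^\delta$ is, like $G_\Delta(\iota-\delta)$, a symmetric Laurent polynomial in $x$ of degree at most $\delta$. Such a polynomial is determined by its first $\delta+1$ coefficients.
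\end{proof}

\section{Small genus}\label{sec:small}

\begin{lemma}\label{lem:exp}
One has
\begin{align*}
\log A&=\log(1+u)-2S_1u^3+O(u^4),\\
\log B&=-2S_1u^2+(S_1+3S_1'+S_2)u^3+O(u^4),\\
\log C&=\log p(x)-(S_1'+S_2)u^2+O(u^3),\\
\log E&=12\log p(x)-12S_1u+6(S_1+S_1')u^2+O(u^3).
\end{align*}
\end{lemma}
\begin{proof}
Write $Q=e^{-y}$, so that $q=xe^{-y}$. Substituting $x=q/Q$ and shifting $n$, we get $\tau=\frac Q{1-Q}+\rho$ and $\sigma=\frac Q{(1-Q)^2}+\sigma_*$, where
\begin{align*}
\rho&=\sum_{w,n\ge1}q^{wn}\big((n+1)Q^w-2n+(n-1)Q^{-w}\big)=-2S_1y+3S_1'y^2+O(y^3),\\
\sigma_*&=\sum_{w,n\ge1}w\,q^{wn}\big([n+1]_\zeta^2Q^w-2[n]_\zeta^2+[n-1]_\zeta^2Q^{-w}\big).
\end{align*}
The equation $\tau=1/u$ reads $e^y=1+u/(1-u\rho)$, which gives $y=\log A$. Next,
\[
u^2Q\sigma=(1-u\rho)^2\Big(1+\frac{(1-Q)^2}Q\,\sigma_*\Big),\qquad \CT\sigma_*=-2S_2y+O(y^2).
\]
Hence $\log B=u\rho+S_2u^3+O(u^4)$, as stated. One also has $\sigma_*(1)=2S_1+O(y)$ and $\nabla=p(q)^{-24}(1-Q)^2(1-2S_1y^2+O(y^3))$. So $\log E=12\log p(q)+O(u^3)$, and
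\begin{equation}\label{eq:pq}
\log p(q)=\log p(x)-S_1u+\tfrac12(S_1+S_1')u^2+O(u^3).
\end{equation}

It remains to treat $C$. As in \eqref{eq:reg}, for $j\ge1$ the series $z_j$ is regular and equal to $1$ at $u=0$. Write $z_j=e^{-y_j}$ and $f_j=x^j/(1-x^j)$. In \eqref{eq:half}, the second sum is $z_j/(1-z_j)-f_j+O(u)$. Eliminating $z_0$ with the equation $j=0$, we obtain
\[
\frac u{y_j}=1-\pi_j+u\Big(\frac12+f_j\Big)+O(u^2),\qquad \pi_j=\frac{\sum_{t\ge j}x^tz_1\cdots z_t}{\sum_{t\ge0}x^tz_1\cdots z_t}.
\]
This first gives $y_j=u/(1-x^j)+O(u^2)$, and then
\begin{align*}
\pi_j&=x^j-\sum_{k\ge1}y_k\big(x^{\max(j,k)}-x^{j+k}\big)+O(u^2)\\
&=x^j-u\Big(jx^j+(1-x^j)\sum_{k>j}f_k\Big)+O(u^2).
\end{align*}
Therefore $y_j-y=f_ju-v_ju^2+O(u^3)$, with
\[
v_j=2f_j+\tfrac52f_j^2+f_j^3+jf_j(1+f_j)+(1+f_j)\sum_{k>j}f_k .
\]
Multiply the identity $f_jf_m=f_{j+m}(1+f_j+f_m)$ by $j$ and sum over $j,m\ge1$. This gives $\sum_{j<k}jf_jf_k=\sum_j\big(\binom j2f_j-jf_j^2\big)$. Hence
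\[
\sum_jjv_j=\sum_j\Big(j\big(f_j+\tfrac32f_j^2+f_j^3\big)+j^2f_j(1+f_j)+j^2f_j\Big)=\tfrac12(S_1+S_1')+S_1'+S_2,
\]
where we used $f_j+f_j^2=\sum_wwx^{wj}$ and $f_j+3f_j^2+2f_j^3=\sum_ww^2x^{wj}$. Since $\log C=\log p(q)+\sum_jj(y_j-y)$, we conclude with \eqref{eq:pq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BM}]
We have $p(x)^{-\chi}AR_g=\sum_{j,k}\frac{\iota^j\ell^k}{j!\,k!}\,\varphi_{j,k}$, where
\[
\varphi_{j,k}=[u^g]\,(\log A)^j(\log B)^k\,p(x)^{-\chi}C^{\chi-12}E .
\]
By Lemma \ref{lem:exp}, $\varphi_{j,k}$ vanishes unless $j+2k\le g$. This proves the first assertion, and the same lemma gives the formula for $AR_2$.

The series $S_2$ is not quasi-modular, even of mixed weight. Indeed, when $s\to0^+$, a quasi-modular form evaluated at $x=e^{-s}$ is a polynomial in $1/s$ up to an exponentially small error. But the Mellin transform of $S_2(e^{-s})$ is $\Gamma(z)\zeta(z)\zeta(z-2)$, where $\Gamma$ and $\zeta$ now denote the functions of Euler and Riemann. It has a pole at $z=-1$, so the asymptotic expansion of $S_2(e^{-s})$ contains the term $s/1440$.

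Now let $g\ge2$, and consider the multiples $d\Delta$ of a polygon defining $X$. Then $\iota$ has degree $2$ in $d$, and $\ell$ has degree $1$. If the conjecture holds, every coefficient of $p(x)^{-\chi}AR_g$ as a polynomial in $d$ is quasi-modular. The only terms of degree at least $2g-5$ in $d$ are those with
\[
(j,k)=(g,0),\ (g-1,0),\ (g-2,1),\ (g-2,0),\ (g-3,1).
\]
By Lemma \ref{lem:exp}, the first three series $\varphi_{j,k}$ are quasi-modular, and so are $\varphi_{g-2,0}-K_X^2S_2$ and $\varphi_{g-3,1}-S_2$. If $K_X^2\ne0$, the coefficient of $d^{2g-4}$ is therefore not quasi-modular. If $K_X^2=0$ and $g\ge3$, the coefficient of $d^{2g-5}$ is not. Finally, if $K_X^2=0$ and $g=2$, the formula for $AR_2$ only involves $S_1$ and $S_1'$.
\end{proof}

\end{document}
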